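\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}

\def\Aut{\mathrm{Aut}}
\def\Gal{\mathrm{Gal}}
\def\Ad{\mathrm{Ad}}
\def\End{\mathrm{End}}
\def\PGL{\mathrm{PGL}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}
\newenvironment{proof}[1][Proof]{\noindent\textit{#1.} }{\hfill$\Box$\medskip}

\title{Discriminant Separability and Commuting Algebraic Correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The theorem of Julia, Fatou and Ritt on commuting rational functions
is extended to arbitrary algebraic correspondences on complex curves.
Two commuting correspondences of infinite order either have a common
iterate, in a sense adapted to reducible curves, or they become, on a
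finite quotient of the curve, affine maps of $\mathbb C$ modulo a
discrete group, Hecke correspondences of a modular or Shimura curve,
or Hecke correspondences of a definite quaternion algebra on the
sphere. The proof rests on three observations. The first is that
commutativity forces a form of {\bf discriminant separability}, the
property found by Dragovi\'c in the equation of a pencil of conics.
The second is that an infinite tower of quotient curves which is only
approximately separable already carries a flat structure. The third
is that, in the absence of a flat structure, the two correspondences
occupy disjoint sets of primes of one quaternion algebra.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

In this paper we determine the commuting pairs of algebraic
correspondences on a complex curve which have no common iterate. The
single-valued case was settled a century ago by Julia \cite{Ju}, Fatou
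\cite{Fa} and Ritt \cite{Ritt} (see also \cite{Er}): two commuting
rational functions of degree at least two either share an iterate or
are induced by affine maps of $\mathbb C$. In Veselov's theory of
discrete integrable systems (\cite{V1}, \cite{V2}, \cite{BV}) the
existence of an independent commuting partner serves as a definition
of integrability, for correspondences as well as for maps. This raises
the problem of finding what replaces Ritt's list in the multivalued
case.

The results known to us restrict at least one member of the pair.
Biquadratic correspondences were studied in \cite{Kri} and \cite{BV},
and correspondences commuting with a modular one in \cite{CU}. If one
member is a rational function, the other is an invariant curve in the
sense of \cite{MS} and \cite{Pa2}. The examples which come from
translations of algebraic groups are discussed in the recent paper
\cite{PiS}. Our Theorem \ref{th:main} makes no assumption on the genus,
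the degrees, symmetry or irreducibility. For rational functions its
hypothesis is exactly that of Ritt.

We start from an idea of Dragovi\'c \cite{Dra}. In the Darboux
coordinates $x,y$, a pencil of conics has an equation $Q(s,x,y)=0$
whose discriminants split:
\begin{equation}\label{eq:sep}
\mathcal D_yQ=J(s)P(x),\qquad \mathcal D_xQ=J(s)P(y).
\end{equation}
Thus the correspondences $Q(s,\cdot,\cdot)=0$ all branch over one
finite set, the zeros of $P$. In \cite{Dra} this property leads to a
two-valued group, to the Kowalevski change of variables and to the
Great Poncelet Theorem. In particular, the members of the pencil
commute.

Our first observation is that the implication can be reversed: {\it a
family of coverings which are carried along by a correspondence of
infinite order branches over one finite set}. Each of two commuting
correspondences supplies such a family for the other. The closest
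earlier idea is due to Pakovich \cite{Pa1}, who obtained invariant
orbifolds from commutative squares of rational functions.

The second observation concerns the part of the pair which these
coverings do not see. It is a tower of quotients of the curve. We
measure the failure of separability by a number, the {\bf defect}, and
show that an infinite tower whose defect grows slowly is a tower of
flat orbifolds.

The third observation is arithmetic. When there is no flat structure,
the pair lifts to two subgroups of $\PGL_2$. A random walk argument
shows that they cannot both be unbounded at the same prime, and this
identifies them as groups of Hecke operators.

Section \ref{sec:prel} contains the definitions, the examples, the main
theorem and its translation into the language of groups. Sections
\ref{sec:sep}, \ref{sec:flat} and \ref{sec:quat} develop the three
observations in turn.

\section{Correspondences and their groups}\label{sec:prel}

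\subsection{Defining notions and the main theorem}

Let $X$ be a smooth connected projective complex curve. A {\it
correspondence} on $X$ is a reduced curve $F\subset X\times X$, no
component of which is a fibre of a projection. Correspondences are
composed as relations, and $F^t$ denotes the transpose. We say that $F$
and $G$ {\it commute} if $F\circ G=G\circ F$ as sets. This holds in
particular if they commute with multiplicities.

\begin{definition}\label{def:iter}
An iterate of $F$ is a composition of copies of $F$ and $F^t$. We say
that $F$ has finite order if its iterates have, all together, finitely
many irreducible components. A common iterate of $F$ and $G$ is a
correspondence of infinite order, each component of which is a
component of an iterate of $F$ and of an iterate of $G$.
\end{definition}

One has to work with components, since every $F$ commutes with
$F\cup(F\circ F)$. For commuting rational functions $f,g$ of degree at
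least two we recover the classical notion. Indeed, assume that
$f^m\ne g^n$ for all $m,n\ge1$. A common component satisfies equations
$f^a(x)=f^b(y)$ and $g^c(x)=g^d(y)$. They give $f^ag^d=f^bg^c$, and so
$a=b$. Finitely many such components lie in one curve $f^a(x)=f^a(y)$,
which has finite order.

\begin{example}
The smooth members of a general pencil (\ref{eq:sep}) are, in a
suitable coordinate, the Euler--Chasles correspondences
$\wp(u)\mapsto\wp(u\pm a)$. Two of them commute, and they have no
common iterate if their shifts are independent points of the elliptic
curve. The maps $z^6$ and $z^{12}$ also commute and have no common
iterate.
\end{example}

\begin{example}
The modular equations of two distinct prime levels define commuting
correspondences on the $j$-line without a common iterate.
\end{example}

\begin{example}[\cite{LPS}, \cite{Moz}]
For a prime $p\equiv1\pmod 4$ there are $p+1$ integer quaternions of
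norm $p$ with odd positive real part. They act on the sphere by
rotations, and the union of the graphs is a correspondence on
$\mathbb{CP}^1$. Two distinct primes give commuting correspondences
without a common iterate.
\end{example}

Let $D$ be a quaternion algebra over a number field $k$, and let $D_0$
be its subspace of elements of trace zero. Denote by $\mathbf P$ the
algebraic group with $\mathbf P(k)=D^*/k^*$. It becomes a matrix group
through its adjoint action on $D_0$. For a finite set $\Sigma$ of primes
of $k$, a subgroup of $\mathbf P(k)$ is {\it $\Sigma$-arithmetic} if it
is commensurable with the group $\mathbf P(\mathcal O_\Sigma)$ of
$\Sigma$-integral points. For $\Sigma=\emptyset$ we say {\it
arithmetic}.

\begin{theorem}\label{th:main}
Let $F$ and $G$ be commuting correspondences of infinite order on $X$
without a common iterate. Then there exist a nonconstant morphism of
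curves $h:X\to Y$, a simply connected Riemann surface $S$, a properly
discontinuous group $\Gamma\subset\Aut\,S$, and a holomorphic map
$\pi:S\to Y$ identifying $\Gamma\backslash S$ with the complement of a
finite set, such that $h\times h$ maps each component of $F$ and of $G$
onto a curve
$$
W_\gamma=\overline{\{(\pi(u),\pi(\gamma u)):u\in S\}},\qquad
\gamma\in\Aut\,S.
$$
Here the bar denotes the Zariski closure. One of the following holds.
\begin{itemize}
\item[(a)] $S=\mathbb C$, so that all the maps $\gamma$ are affine.
\item[(b)] $S$ is the upper half-plane, and $\Gamma$ is an arithmetic
group of a quaternion algebra $D$ over a totally real field $k$, split
at exactly one real place.
\item[(c)] $S=\mathbb{CP}^1$, and $\Gamma$ is a finite subgroup of
$D^*/k^*$ for a totally definite quaternion algebra $D$ over a totally
real field $k$.
\end{itemize}
In the cases (b) and (c) there are disjoint nonempty finite sets
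$\Sigma_F,\Sigma_G$ of primes of $k$ with the following property. The
group generated by $\Gamma$ and the maps $\gamma$ of $F$ is
$\Sigma_F$-arithmetic, and the corresponding group for $G$ is
$\Sigma_G$-arithmetic.
\end{theorem}

The examples show that all three cases occur. The morphism $h$ cannot
be omitted, because the preimages of commuting correspondences under
any $h\times h$ commute.

\subsection{The group of a commuting pair}

We use the Galois theory of transcendental extensions (\cite{PS}; for
correspondences see \cite{Kr}). Let $\Omega$ be an algebraic closure of
$K=\mathbb C(X)$, and put
$$
\mathcal A=\Aut(\Omega/\mathbb C),\qquad U=\Gal(\Omega/K).
$$
The group $\mathcal A$ is locally compact, with $U$ as a compact open
subgroup. Let $\mu$ be the left Haar measure with $\mu(U)=1$. Every
compact open subgroup $M$ equals $\Gal(\Omega/K_M)$, where
$K_M=\Omega^M$ is the function field of a curve $X_M$. The stabilizer
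of a nonconstant element of $\Omega$ is compact.

For $g\in\mathcal A$ let $Z_g$ be the curve with function field
$K\cdot gK$. The inclusion of $K$ and the map $g:K\to gK$ define
morphisms $p,q:Z_g\to X$ of degrees $d(g)$ and $d(g^{-1})$, where
$d(g)=[U:U\cap gUg^{-1}]$. They make $Z_g$ the normalization of an
irreducible correspondence. In this way correspondences are identified
with finite unions of double cosets $UgU$. Transposition becomes
inversion, and composition becomes multiplication in the reverse order.

A subgroup of a group is {\it commensurated} if it is commensurable
with all its conjugates. A closed subgroup of $\mathcal A$ is {\it
locally elliptic} if each of its compact subsets lies in a compact
subgroup.

From now on $F$ and $G$ are as in Theorem \ref{th:main}. Let
$\mathcal F,\mathcal G\subset\mathcal A$ be the corresponding sets, so
that $\mathcal{FG}=\mathcal{GF}$. Put
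$$
H_F=\langle\mathcal F\rangle,\quad H_G=\langle\mathcal G\rangle,\quad
H=\langle H_F,H_G\rangle,\quad T=H_F\cap H_G,\quad
N=\bigcap_{g\in H}gTg^{-1}.
$$
The groups $H_F$ and $H_G$ contain $U$ and are compactly generated. By
Definition \ref{def:iter}, our hypotheses say that {\it $H_F$ and $H_G$
are not compact, and $T$ is locally elliptic}. The group $N$ is closed,
normal in $H$ and locally elliptic.

\begin{lemma}\label{lem:comm}
\begin{itemize}
\item[(i)] The subgroups $H_F$ and $H_G$ are commensurated in $H$, and
$H=H_FH_G$.
\item[(ii)] The set $H/H_G$ is infinite, and it is the vertex set of a
connected locally finite $H$-invariant graph.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $g\in\mathcal G$ we have
$g\mathcal F\subset\mathcal{FG}\subset\mathcal FH_G$. So $g$ maps the
finite set $\mathcal FH_G/H_G$ into itself, and therefore onto itself.
Hence $H_G\mathcal F\subset\mathcal FH_G$. The sets $\mathcal F^{-1}$
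and $\mathcal G^{-1}$ commute too, so
$H_G\mathcal F^{-1}\subset\mathcal F^{-1}H_G$. These inclusions show
that the elements of $\mathcal F$ commensurate $H_G$ and that
$H=H_FH_G$. The roles of $F$ and $G$ can be exchanged.

(ii) Join $gH_G$ to $gfH_G$ for $f\in\mathcal F\cup\mathcal F^{-1}$. By
the proof of (i), this graph is well defined and has the required
properties. If $H/H_G=H_F/T$ were finite, then $T$ would be compactly
generated, hence compact, and $H_F$ would be compact.
\end{proof}

\section{Separation of the discriminants}\label{sec:sep}

The next theorem is the general form of the property (\ref{eq:sep}).
The subgroup $J'$ takes the place of the pencil parameter, and the set
$\mathcal B$ takes the place of the zeros of $P$.

\begin{theorem}\label{th:sep}
Let $J\subset\mathcal A$ be an open, compactly generated, noncompact
subgroup, and let $M\subset J$ be a compact open subgroup. There is a
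finite set $\mathcal B\subset X_M$ such that, for every open normal
subgroup $J'$ of finite index in $J$, the covering
$X_{M\cap J'}\to X_M$ is unramified outside $\mathcal B$.
\end{theorem}

\begin{proof}
Let $J=\langle M,g_1,\dots,g_m\rangle$. Let $Z$ be the disjoint union
of the curves with function fields $K_i=K_M\cdot g_iK_M$, and let
$p,q:Z\to X_M$ be the two projections. Call $z\in Z$ {\it regular} if
both $p$ and $q$ are unramified at $z$. Form a graph on the set $X_M$
by joining $p(z)$ to $q(z)$ for all regular $z$. Let $\mathcal B$ be
the union of its finite connected components.

Put $E=K_{M\cap J'}$. Since $J'$ is normal,
$$
E\cdot K_i=\Omega^{M\cap g_iMg_i^{-1}\cap J'}=g_iE\cdot K_i.
$$
At a regular point $z$, this Galois extension of $K_i$ is ramified if
and only if $E/K_M$ is ramified at $p(z)$, and also if and only if
$E/K_M$ is ramified at $q(z)$. So the branch set of $E/K_M$ is a union
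of connected components of the graph. Being finite, it lies in
$\mathcal B$.

It remains to see that $\mathcal B$ is finite. This follows from
\cite{Bel} (see also \cite{Kr}, \cite{Buch}); we include the short
argument, which is the residue method of Jouanolou. Only finitely many
components contain an image of a nonregular point. Any other finite
component $C$, viewed as a reduced divisor, satisfies $p^*C=q^*C$.
Suppose that there are infinitely many of these. The $1$-forms $\eta$
on $X_M$ with simple poles, whose residue divisor is a linear
combination of such divisors $C$, then form a space of infinite
dimension. For each of them $p^*\eta-q^*\eta$ is holomorphic on $Z$.
Hence $p^*\eta=q^*\eta$ for two linearly independent forms. Their ratio
is a nonconstant function fixed by $M$ and by all $g_i$. Thus $J$ is
compact, a contradiction.
\end{proof}

\begin{corollary}\label{cor:sep}
The extension $\Omega^{U\cap N}/K$ is ramified over finitely many
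points of $X$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:comm}, the orbits of $H_G$ on $H/H_G$ are finite.
So the kernel $N_G$ of the action of $H$ on $H/H_G$ is an intersection
of open normal subgroups of finite index in $H_G$. By Theorem
\ref{th:sep}, $\Omega^{U\cap N_G}/K$ has a finite branch set. The same
holds for the kernel $N_F$ of the action on $H/H_F$. Since
$N=N_F\cap N_G$, our field is the compositum of these two.
\end{proof}

If $N$ is compact, this gives the separability of the whole pair on a
quotient of $X$. We return to that case in Section \ref{sec:quat}.

\section{Approximate separability and flat orbifolds}\label{sec:flat}

An {\it orbifold} is a curve $Y$ with a function
$\nu:Y\to\{1,2,\dots,\infty\}$ which equals $1$ outside a finite set.
Put
$$
\kappa(Y,\nu)=2g_Y-2+\sum_{w\in Y}\left(1-\frac1{\nu(w)}\right),
$$
where $g_Y$ is the genus. A morphism $\varphi$ with local degrees
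$e_\varphi$ is a {\it covering of orbifolds} if
$\nu(\varphi(w))=e_\varphi(w)\nu(w)$ for all $w$.

We use the following classical facts. If $\kappa>0$, then
$\kappa\ge1/42$. If $\kappa<0$ and the finite values of $\nu$ are at
most $100$, then $\kappa\le-1/100$. If $\kappa=0$, the orbifold is
called {\it flat}. Its part $\{\nu<\infty\}$ is then a quotient of the
$u$-plane $\mathbb C$ by a group of affine maps, and $(du)^{12}$
descends to a meromorphic differential on $Y$. This {\it flat
differential} is defined up to a constant factor, and it is compatible
with coverings.

\subsection{The defect of a correspondence}

For $g\in\mathcal A$ define
$$
\Delta(g)=\frac{d(g^{-1})}{d(g)},\qquad
r(g)=\frac1{d(g)}\sum_{z\in Z_g,\ e_p(z)\ne e_q(z)}e_p(z).
$$
We call $r(g)$ the {\it defect}. Both functions depend only on $UgU$,
so they are bounded on compact sets.

\begin{lemma}\label{lem:defect}
The map $\Delta:\mathcal A\to\mathbb Q_{>0}$ is a homomorphism, trivial
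on compact subgroups, and
\begin{equation}\label{eq:subadd}
r(gg')\le r(g)+\Delta(g)\,r(g').
\end{equation}
\end{lemma}

\begin{proof}
The curve with function field $K\cdot gK\cdot gg'K$ has three maps to
$X$. Denote their degrees by $n_0,n_1,n_2$ and their local degrees by
$e_0,e_1,e_2$. Then $\Delta(g)$, $\Delta(g')$, $\Delta(gg')$ are equal
to $n_1/n_0$, $n_2/n_1$, $n_2/n_0$. So $\Delta$ is a homomorphism. The
image of a compact subgroup is finite, hence trivial. The defect may be
computed on any curve covering $Z_g$, and therefore
$$
n_0\,r(gg')=\sum_{e_0\ne e_2}e_0\le\sum_{e_0\ne e_1}e_0+
\sum_{e_1\ne e_2}e_1=n_0\,r(g)+n_1\,r(g').
$$
\end{proof}

Let $M\supset U$ be a compact subgroup and $n=[M:U]$. The sheets of
$X\to X_M$ are the elements of $M/U$. For $w\in X_M$ choose an inertia
group over $w$ in $M$, and let $\ell_w(i)$ be the length of the orbit
of the sheet $i$ under this group. This is the local degree of
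$X\to X_M$ at the corresponding point. Define an orbifold by majority:
$\nu_M(w)=e$ if $e\le100$ and $\ell_w=e$ on more than $n/2$ sheets, and
$\nu_M(w)=\infty$ if there is no such $e$.

The next lemma combines the averaging argument of \cite{CS} with a
Riemann--Hurwitz count for almost uniform ramification, of the kind used
in \cite{NZ}.

\begin{lemma}\label{lem:flat}
Let $P\subset P'$ be symmetric finite unions of double cosets of $U$,
containing $U$ and generating compact groups $M\subset M'$. Suppose
that $r\le R$ on $P'$ and
$$
\mu(P)\ge10^8(R+g_X+1).
$$
Then the orbifolds $(X_M,\nu_M)$ and $(X_{M'},\nu_{M'})$ are flat, and
the natural map between them is a covering of orbifolds.
\end{lemma}

\begin{proof}
For a measurable set $C\subset M$ and $g\in M$ put
$$
\partial_C(g)=\mu\{m\in C: mg\notin C\}.
$$
The measure is bi-invariant on $M$. Hence $\partial_C$ is subadditive,
and it does not change when $C$ is replaced by its complement. If
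$P''\subset M$ has positive measure and $\mu(P'')\ge2\mu(C)$, then for
each $m$ at least half of the elements $g\in P''$ satisfy $mg\notin C$.
Thus
\begin{equation}\label{eq:mean}
\frac1{\mu(P'')}\int_{P''}\partial_C\,d\mu\ge\frac{\mu(C)}2.
\end{equation}

{\it Step 1: few sheets disagree with the majority.} Fix $e\le100$ and
put $C_w=\{m\in M:\ell_w(mU)=e\}$. For $g\in M$, the sheets of
$Z_g\to X_M$ are the pairs $(mU,mgU)$, and each pair accounts for a set
of elements $m$ of measure $1/d(g)$. A point $z\in Z_g$ over $w$
corresponds to an inertia orbit of
$$
e_p(z)\,\ell_w(mU)=e_q(z)\,\ell_w(mgU)
$$
such pairs. If $m\in C_w$ and $mg\notin C_w$, then $e_p(z)\ne e_q(z)$,
and the orbit consists of $e\cdot e_p(z)$ pairs. Consequently
\begin{equation}\label{eq:boundary}
\sum_w\partial_{C_w}(g)\le e\,r(g)\le eR\qquad(g\in P).
\end{equation}

Let $s_w=\min(\mu(C_w),n-\mu(C_w))$ and
$j=\lfloor2s_w/\mu(P)\rfloor$. If $P^{3j+1}\ne M$, there are elements
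of word length $0,3,\dots,3j$ with respect to $P$. They give $j+1$
disjoint translates of $P$ inside $P^{3j+1}$. So
$\mu(P^{3j+1})\ge2s_w$ in all cases. Apply (\ref{eq:mean}) to this set
and to the smaller of $C_w$ and its complement. By subadditivity and
(\ref{eq:boundary}),
$$
\frac{s_w}2\le(3j+1)eR\le\frac{6eR}{\mu(P)}s_w+eR\le\frac{s_w}4+eR.
$$
Hence $s_w\le4eR\le\mu(P)/2$. Now (\ref{eq:mean}) applies with
$P''=P$ for every $w$, and (\ref{eq:boundary}) gives
$\sum_ws_w\le2eR$.

Call a pair $(w,i)$ {\it exceptional} if $\nu_M(w)$ is finite and
differs from $\ell_w(i)$, or if $\nu_M(w)=\infty$ and
$\ell_w(i)\le100$. Summing over $e$, we find at most $2\cdot10^4R$
exceptional pairs.

{\it Step 2: flatness.} Let $\kappa=\kappa(X_M,\nu_M)$, and let $c$ be
the number of points with $\nu_M=\infty$. The Riemann--Hurwitz formula
reads
$$
\kappa=\frac{2g_X-2}n+\frac1n\sum_{w,i}
\left(\frac1{\ell_w(i)}-\frac1{\nu_M(w)}\right).
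$$
Since $n\ge\mu(P)$, Step 1 gives
$-10^{-3}\le\kappa\le10^{-3}+c/100$. Also $\kappa\ge c-2$, so $c\le2$.
Thus $-1/100<\kappa<1/42$, and $\kappa=0$. Steps 1 and 2 apply equally
to $P'$ and $M'$.

{\it Step 3: the covering.} Let $w\in X_M$ lie over $w'\in X_{M'}$ with
local degree $a$, and suppose that $\nu_{M'}(w')$ is finite. There are
fewer than $n/2$ exceptional pairs for $M'$. So more than $n/2$ of the
sheets over $w$ satisfy $a\,\ell_w(i)=\nu_{M'}(w')$, and therefore
$a\,\nu_M(w)=\nu_{M'}(w')$. The Riemann--Hurwitz formula now gives
$$
[M':M]\,\kappa(X_{M'},\nu_{M'})-\kappa(X_M,\nu_M)=\sum\frac1{\nu_M(w)},
$$
where the sum runs over the points $w$ with $\nu_{M'}(w')=\infty$. The
left side is zero, so $\nu_M(w)=\infty$ at all these points.
\end{proof}

\begin{proposition}\label{prop:growth}
Let $T'\supset U$ be a locally elliptic commensurated subgroup of $H$.
Suppose that $T'$ contains an increasing sequence of symmetric finite
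unions of double cosets $P_j\supset U$, such that $\mu(P_j)$ grows at
least exponentially and $\max_{P_j}r$ grows at most polynomially in
$j$. Then the case (a) of Theorem \ref{th:main} holds.
\end{proposition}

\begin{proof}
The groups $M_j=\langle P_j\rangle$ are compact. For all $j$ from some
$j_0$ on, Lemma \ref{lem:flat} applies to $P_j\subset P_{j+1}$. So the
flat differentials of the curves $X_{M_j}$, viewed as differentials of
$\Omega/\mathbb C$, are constant multiples of one differential
$\omega$. Let $t\in T'$. For large $j$ the lemma also applies to
$P_j\subset P_j\cup UtU\cup Ut^{-1}U$. It shows that $\omega$ comes
from a curve whose function field is fixed by $t$. Thus $T'$ fixes
$\omega$.

For $g\in H$, the function $g\omega/\omega\in\Omega$ is fixed by the
noncompact open group $T'\cap gT'g^{-1}$, so it is constant. Let
$Y=X_{M_{j_0}}$, with the natural map $h:X\to Y$ and the uniformization
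$\pi:\mathbb C\to Y$. On $Z_g$, the flat coordinates $u$ and $u'$ of
$h\circ p$ and $h\circ q$ satisfy locally $du'=a\,du$ with a constant
$a\ne0$. So the image of $Z_g$ in $Y\times Y$ is $W_\gamma$ with
$\gamma(u)=au+b$.
\end{proof}

The proposition remains valid when $U$ and $X$ are replaced by a
compact subgroup $M\supset U$ of $H$ and the curve $X_M$. One only has
to compose $h$ with $X\to X_M$.

\subsection{The case of an infinite tower}

\begin{theorem}\label{th:tower}
If $N$ is not compact, then the case (a) of Theorem \ref{th:main}
holds.
\end{theorem}

\begin{proof}
Let $H^0=H\cap\ker\Delta$. It is open and normal in $H$, and it
contains $T$.

{\it Case 1: $H^0$ is locally elliptic.} Then $\Delta(H_G)\ne1$, since
$H_G$ is compactly generated and not compact. We claim that the group
$\Delta(H)$ has rank at least two. Otherwise $H^0H_G$ has finite index
in $H$, and a finite set $V$ of vertices of the graph $H/H_G$ meets all
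orbits of $H^0$. For each neighbour of $V$ choose an element of $H^0$
which moves it into $V$. The translates of $V$ under the group generated
by these elements form a set closed under adjacency, so they cover the
graph. But this group is relatively compact and has finite orbits. This
contradicts Lemma \ref{lem:comm}(ii).

Choose $a,b\in H$ such that $\alpha=\Delta(a)>1$ and
$\beta=\Delta(b)<1$ are multiplicatively independent. Put $g_0=1$. Let
$g_{j+1}=g_ja$ if $\Delta(g_j)\le1$, and $g_{j+1}=g_jb$ otherwise. Then
$\beta\le\Delta(g_j)\le\alpha$ for all $j$, and (\ref{eq:subadd}) gives
$r=O(j)$ on $g_jUg_j^{-1}$.

We have $\Delta(g_j)=\alpha^m\beta^{j-m}$ for some $m$. By
independence, the product of the numerator and the denominator of this
fraction grows exponentially in $j$. The fraction lies in
$[\beta,\alpha]$, so the numerator itself grows exponentially. It
divides $d(g_j^{-1})=\mu(g_jUg_j^{-1}U)$. Hence Proposition
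\ref{prop:growth} applies to $T'=H^0$ and
$P_j=\bigcup_{i\le j}Ug_iUg_i^{-1}U$.

{\it Case 2: $H^0$ is not locally elliptic.} Then some symmetric finite
union of double cosets $\Phi$, with $U\subset\Phi\subset H^0$, generates
a noncompact group $J$. We take $T'=UN$. It lies in $T$, and it is
commensurated because $N$ is normal. For a compact subgroup $C$ with
$U\cap N\subset C\subset N$ put
$$
C_j=\langle gCg^{-1}:g\in\Phi^j\rangle,\qquad j\ge1.
$$
These are increasing compact open subgroups of $N$, normalized by $U$.
If $C_j=C_{j+1}$, then $J$ normalizes $C_j$.

Suppose first that the sequence is strictly increasing for some $C$.
For $j\ge2$ choose $t_j\notin C_{j-1}$ of the form $gcg^{-1}$, with
$g\in\Phi^j$ and $c\in C$. Since $C_{j-1}U\cap N=C_{j-1}$, the element
$t_j$ lies outside the group $C_{j-1}U$. By induction, the $2^{j-1}$
products
$$
t_j^{\varepsilon_j}\cdots t_3^{\varepsilon_3}t_2^{\varepsilon_2},
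\qquad\varepsilon_i\in\{0,1\},
$$
lie in distinct left cosets of $U$. By (\ref{eq:subadd}), they and their
inverses have defect $O(j^2)$. Let $P_j$ be the union of the double
cosets of these elements. Proposition \ref{prop:growth} applies.

In the remaining case, $N$ is a directed union of compact subgroups
$C\supset U\cap N$ normalized by $J$. Fix one of them, $C^0$, and put
$M=UC^0$, so that $M\cap N=C^0$. Let $\mathcal B\subset X_M$ be the set
given by Theorem \ref{th:sep} for the group $JC^0$. For any other such
$C\supset C^0$, the group $JC^0$ acts by conjugation on the finite set
$C/C^0$. Let $J'$ be the kernel. Under the bijection $C/C^0=CM/M$, the
action of $M$ becomes left translation. So $X_{M\cap J'}$ is the Galois
closure of $X_M\to X_{CM}$, and it is unramified over
$X_M\setminus\mathcal B$.

Now form the curves $Z_g$ and the defect with respect to $X_M$. We have
shown that for every $g\in NM=T'$ both projections $p,q$ are unramified
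outside $\mathcal B$. They have the same degree $d(g)$. A point with
$e_p(z)\ne e_q(z)$ has either $p(z)\in\mathcal B$, or $e_p(z)=1$ and
$q(z)\in\mathcal B$. Therefore $r(g)\le2|\mathcal B|$ on $T'$. As $N$ is
not compact, $T'$ contains a strictly increasing sequence of compact
subgroups $P_j\supset M$. Proposition \ref{prop:growth} applies once
more.
\end{proof}

\section{Uniformization, quaternion algebras and the Poncelet
theorem}\label{sec:quat}

\subsection{Lifting to the universal covering}

Assume now that $N$ is compact. Put $M=T$ if $T$ is compact, and $M=UN$
otherwise. Let $h:X\to Y=X_M$ be the natural map. The group $H$ acts on
the field $E=\Omega^N$. By Corollary \ref{cor:sep}, the Galois extension
$E/K_M$ has finitely many branch points. The orders $\nu(w)$ of its
inertia groups, finite or not, make $Y$ an orbifold.

This orbifold is uniformizable. Indeed, either $\nu$ takes the value
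$\infty$, or a finite Galois subextension of $E$ has exactly the indices
$\nu$. Let $\pi:S\to\{\nu<\infty\}$ be its universal covering, with deck
group $\Gamma$.

For $g\in H$ let $Z$ be the curve with function field
$K_M\cdot gK_M\subset E$. Make it an orbifold by means of the
ramification of $E$ over it. Since $gE=E$, both projections $Z\to Y$
are coverings of orbifolds. So $S$ is also the universal covering of
$Z$, and the image of $Z$ in $Y\times Y$ is $W_\gamma$ for some
$\gamma\in\Aut\,S$ which commensurates $\Gamma$.

Such a curve $W_\gamma$ determines $\Gamma\gamma\Gamma$, and the
components of $W_\gamma\circ W_{\gamma'}$ are the curves $W_\delta$ with
$\delta\in\gamma\Gamma\gamma'$. We obtain a bijection between
$M\backslash H/M$ and $\Gamma\backslash\Lambda/\Gamma$, for a group
$\Lambda\subset\Aut\,S$, which respects inversion and reverses products.
Let $A,B\subset\Lambda$ correspond to $H_F,H_G$. Our hypotheses and
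Lemma \ref{lem:comm} are statements about products of double cosets, and
they become the following.
\begin{itemize}
\item[(1)] The groups $A$ and $B$ are finitely generated and contain
$\Gamma$ with infinite index.
\item[(2)] They are commensurated in $\Lambda$, and $\Lambda=AB$.
\item[(3)] Either $A\cap B=\Gamma$, or $A\cap B$ is a strictly
increasing union of groups in which $\Gamma$ has finite index.
\end{itemize}

If $S=\mathbb C$, we are in the case (a).

If $S$ is the half-plane, then $\Gamma$ is a lattice. As in \cite{Moc},
we use the theorem of Margulis \cite{Mar}: a lattice in
$\mathrm{PSL}_2(\mathbb R)$ of infinite index in its commensurator is
arithmetic. So $\Gamma$ comes from an algebra $D$ as in (b). Its
commensurator lies in $\mathbf P(k)$, and $k$ is generated by the traces
of $\Ad\,\Gamma$ (see \cite{MR}). The covolumes of Fuchsian lattices are
bounded from below, so (3) gives $A\cap B=\Gamma$.

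Let $S=\mathbb{CP}^1$, so that $\Gamma$ is finite. If $\Lambda$ is not
Zariski dense in $\PGL_2(\mathbb C)$, then in a suitable coordinate it
fixes $\infty$ or preserves $\{0,\infty\}$. Replacing $\pi$ by
$\pi|_{\mathbb C}$ or by $\pi\circ\exp$, we reach the case (a). Suppose
that $\Lambda$ is dense. Then every infinite commensurated subgroup is
dense, because the identity component of its Zariski closure is normal.
This applies to $A$ and $B$. An infinite locally finite subgroup of
$\PGL_2(\mathbb C)$ is a directed union of cyclic or dihedral groups, so
it is solvable and not dense. Hence again $A\cap B=\Gamma$.

In the two remaining cases, therefore, {\it $A$ and $B$ are Zariski
dense in $\PGL_2$ and $A\cap B=\Gamma$}.

\subsection{Arithmeticity}

The arguments of this subsection follow the pattern of Margulis's
arithmeticity theorem \cite{Mar} and of its versions for lattices in
products (\cite{Mon}, \cite{BFS}). For $\PGL_2$ they can be given
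directly.

Let $L$ be a local field of characteristic zero. We need two results of
Furstenberg (see \cite{BQ}, Chapter 4, and \cite{Mar}).
\begin{itemize}
\item[(F1)] Let $g_1,g_2,\dots$ be independent elements of $\PGL_2(L)$
with a common law, whose support generates an unbounded Zariski dense
semigroup. Then, almost surely, all nonzero limit points of scalar
multiples of the matrices $g_1\cdots g_n$ have rank one and have the
same image in $\mathbb P^1(L)$.
\item[(F2)] A subgroup of $\PGL_2(L)$ which preserves a probability
measure on $\mathbb P^1(L)$ is bounded or preserves a set of at most two
points.
\end{itemize}

\begin{lemma}\label{lem:walk}
Let $\rho:\Lambda\to\PGL_2(L)$ be a homomorphism such that
$\rho(\Gamma)$ is bounded and $\rho(A)$, $\rho(B)$ are Zariski dense.
Then one of the groups $\rho(A)$, $\rho(B)$ is bounded.
\end{lemma}

\begin{proof}
Suppose that $\rho(A)$ is unbounded. As in Lemma \ref{lem:comm}, the set
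$\Lambda/B=A/\Gamma$ carries a connected locally finite
$\Lambda$-invariant graph. Let $a_nB$, with $a_n\in A$, be the simple
random walk on it which starts at the vertex $B$.

Let $C$ be the closure of $\rho(\Gamma)$. Take the average of the
translates $\rho(a)m_C$ of its Haar measure over the neighbours
$a\Gamma$ of the initial vertex. This law is bi-invariant under $C$. For
its random products, the process $g_1\cdots g_nC$ has the same
distribution as $\rho(a_n)C$. The conclusion of (F1), and the limit
line, do not change if the sequence is multiplied on the right by a
bounded sequence. So almost every path defines a line
$\xi\in\mathbb P^1(L)$.

An element $b\in B$ fixes the initial vertex, and so it preserves the
law of the path. Write $ba_n=a_n'b_n$ with $a_n'\in A$ and $b_n\in B$.
Then $b_n\in B\cap AbA$. By (2), $AbA$ is a finite union of cosets
$A\lambda$, and each of them meets $B$ in at most one coset of $\Gamma$.
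Hence the sequence $\rho(b_n)$ is bounded, and the line of the path
$a_n'B$ is $\rho(b)\xi$. Thus $\rho(B)$ preserves the distribution of
$\xi$. By (F2) it is bounded.
\end{proof}

\begin{proposition}\label{prop:definite}
If $S=\mathbb{CP}^1$, then the traces of $\Ad\,\Lambda$ generate a
totally real number field $k$, and $\Lambda\subset D^*/k^*$ for a
totally definite quaternion algebra $D$ over $k$.
\end{proposition}

\begin{proof}
Let $\tau$ be any field automorphism of $\mathbb C$. By Lemma
\ref{lem:walk}, one of the groups $\tau A$, $\tau B$ is bounded. Its
closure is compact and Zariski dense, hence conjugate to
$\mathrm{PSU}_2$. This closure is connected and commensurated by
$\tau\Lambda$, so it is normalized by $\tau\Lambda$. Since
$\mathrm{PSU}_2$ is its own normalizer, $\tau\Lambda$ is bounded.

Thus all conjugates of the traces of $\Ad\,\Lambda$ lie in $[-1,3]$, and
these traces are totally real algebraic numbers. As $\Lambda$ is finitely
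generated, $k$ is a number field. By Vinberg's theorem \cite{Vin}, a
Zariski dense subgroup of an adjoint simple group lies in the rational
points of a form defined over the field of its adjoint traces. The forms
of $\PGL_2$ are the groups $\mathbf P$ of quaternion algebras. Finally,
$D$ is definite at every real place, because $\PGL_2(\mathbb R)$ has no
bounded Zariski dense subgroup.
\end{proof}

In both cases we now have $\Lambda\subset\mathbf P(k)$, the group
$\Gamma$ is arithmetic, and $k$ is the field of traces of
$\Ad\,\Lambda$. Let $\Sigma_F$ and $\Sigma_G$ be the sets of primes $v$
at which $A$ and $B$, respectively, are unbounded in $\mathbf P(k_v)$.
They are finite by (1). They are disjoint by Lemma \ref{lem:walk},
applied over an extension of $k_v$ which splits $D$.

\begin{proposition}\label{prop:arith}
The group $A$ is $\Sigma_F$-arithmetic, the group $B$ is
$\Sigma_G$-arithmetic, and both sets of primes are nonempty.
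\end{proposition}

\begin{proof}
By symmetry it is enough to treat $A$. Put
$\Theta=\mathbf P(\mathcal O_{\Sigma_F})$. The group $A$ is finitely
generated and bounded outside $\Sigma_F$, so $A_0=A\cap\Theta$ has
finite index in $A$. By (1), $\Sigma_F\ne\emptyset$. We denote by a bar
the closure in $\Pi=\prod_{v\in\Sigma_F}\mathbf P(k_v)$.

We show first that the compact group $\bar B$ is open. Let
$\mathcal R$ be the $\mathbb Q$-span of $\Ad\,\Lambda$. By Burnside's
theorem, $k\mathcal R=\End_kD_0$. So $\mathcal R$ is a prime algebra of
finite dimension, hence simple. Its centre $k'$ lies in $k$, and
$\mathcal R\otimes_{k'}k=\End_kD_0$. The traces of $\mathcal R$ then lie
in $k'$. Thus $k'=k$ and $\mathcal R=\End_kD_0$.

For a rational prime $p$, project $\bar B$ to the factors of $\Pi$ with
$v\mid p$. The Lie algebra of the image is a $\mathbb Q_p$-subspace of
$\bigoplus D_0\otimes_kk_v$. It is invariant under $\mathcal R$ by (2),
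so it is a sum of some of the summands. It contains all of them, since
$B$ is infinite and embeds in each factor. So the image is open. A closed
subgroup of a product of pro-$p$ groups with distinct $p$ is the product
of its projections. Applying this to a subgroup of finite index, we see
that $\bar B$ is open.

It follows that $\bar\Lambda=A\bar B$. For $v\in\Sigma_F$, the open
subgroup $\bar\Lambda\cap\mathbf P(k_v)$ of
$\mathbf P(k_v)=\PGL_2(k_v)$ is normalized by the unbounded image of
$A$. Compact open subgroups of $\PGL_2(k_v)$ have compact normalizers,
so this subgroup is not compact. By a theorem of Tits \cite{Pr}, an open
noncompact subgroup of $\PGL_2(k_v)$ contains $\mathrm{PSL}_2(k_v)$.
Hence $A\bar B$ has finite index in $\Pi$.

Therefore $A_0$ has finitely many orbits on $\Pi/\bar B$, and $\Theta$
is a finite union of double cosets $A_0\theta\Theta_0$, where
$\Theta_0=\Theta\cap\bar B$. The group $\Theta_0$ is arithmetic, so it
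is commensurable with $\theta^{-1}(\Gamma\cap A_0)\theta$. Thus each
double coset is a finite union of cosets of $A_0$, and
$[\Theta:A_0]<\infty$.
\end{proof}

Together with Theorem \ref{th:tower}, this completes the proof of
Theorem \ref{th:main}.

\subsection{Back to the pencil equation}

We can now state the converse to the property (\ref{eq:sep}).

\begin{corollary}
Let $F$ and $G$ be as in Theorem \ref{th:main}. There is a finite set
$\mathcal B\subset Y$ with the following property. For every component
of every iterate of $(h\times h)(F\cup G)$, both projections from its
normalization to $Y$ are unramified outside $\mathcal B$.
\end{corollary}

\begin{proof}
Each such component is a curve $W_\gamma$. Both of its projections have
finite fibres, so $\gamma$ commensurates $\Gamma$. Its normalization is
the compactification of $(\Gamma\cap\gamma^{-1}\Gamma\gamma)\backslash S$.
Take for $\mathcal B$ the set of critical and omitted values of $\pi$.
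\end{proof}

The Darboux coordinates with respect to a conic identify symmetric
correspondences on $\mathbb{CP}^1$ with plane curves: two tangents to
the conic correspond when they meet on the curve. So Theorem
\ref{th:main} also describes the pairs of plane curves of arbitrary
degrees whose Poncelet constructions commute, do not close up, and have
no common iterate. The conics of a pencil belong to the case (a). The
cubic and the quartic given by the modular equations of levels $2$ and
$3$ belong to the case (b).

\medskip

{\bf Conclusion} {\it Independent correspondences commute for two
reasons only: the affine structure which underlies the Poncelet theorem,
and the commutation of Hecke operators at different primes.}

\end{document}
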